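\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Absence of diffusion in the quantized radiation field]{Absence of diffusion for an atom in a random potential coupled to the quantized radiation field}
\author{Claude}
\date{Autonomous unpublished manuscript}

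\begin{document}

\begin{abstract}
A neutral atom moves in a random potential and interacts, through its electric dipole moment, with massless photons. We show that Anderson localization survives this interaction up to logarithms. At small, fixed coupling, the distance travelled by the atom in time $t$ is at most a power of $\log t$. This holds for all times and all states of the field, provided that the total energy lies in the localized regime of the uncoupled atom and below the Cherenkov threshold. No infrared cut-off is imposed. The proof is a multiscale analysis of a resolvent from which the emission of hard photons has been removed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and the main result}

Faupin, Fr\"ohlich and Schubnel \cite{FFS} proved that a freely moving neutral atom, weakly coupled to the quantized electromagnetic field, has an analytic dispersion law at subluminal momenta. One of their motivations was to understand the motion of such an atom in an external potential. We study this motion, for all times, when the potential is random.

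Without the field, an atom of low energy is trapped by the disorder \cite{An,FS}, because distant traps have different energies. A massless field threatens this mechanism: any energy difference, however small, can be made up by a photon. We prove that, in states of finite energy, the resulting motion is at most polylogarithmic in time. We use units in which $\hbar=c=1$.

\subsubsection{The Hamiltonian}
A photon is labelled by $k=(\omega,\hat k,\alpha)\in\R_+\times\Sigma$, where $\omega$ is its frequency and $(\hat k,\alpha)\in\Sigma:=S^2\times\{1,2\}$ gives its direction and polarization. We use the measure $dk=d\omega\,d\hat k$, summed over $\alpha$. The Hilbert space is
\[
\mathcal H=L^2(\R^3)\otimes\mathbb C^2\otimes\mathcal F\big(L^2(\R_+\times\Sigma)\big),
\]
where $\mathcal F$ denotes the symmetric Fock space. The Hamiltonian is
\begin{equation}\label{H}
H=h+\begin{pmatrix}\omega_0&0\\0&0\end{pmatrix}+H_f+\lambda H_I,\qquad h=\frac{\pp^2}{2m}+\sum_{b\in\Z^3}v_b\,u(x-b).
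\end{equation}
Here $m>0$, $\omega_0\ge0$, $\lambda\in\R$, $\pp=-i\nabla_x$, $H_f=\int\omega\,a^*(k)a(k)\,dk$, and
\begin{equation}\label{HI}
H_I=\int g(\omega)\big(e^{-i\omega\hat k\cdot x}D(\hat k,\alpha)\,a^*(k)+h.c.\big)\,dk,\qquad g(\omega)=\omega^{3/2}e^{-\omega^2}.
\end{equation}
The matrix $D(\hat k,\alpha)=-i\vec\epsilon_\alpha(\hat k)\cdot\vec\tau$ is built from the polarization vectors and the Pauli matrices $\vec\tau$.

For positions of the atom, $|x|$ denotes the maximum norm. The indicator function of the unit cube centered at $b\in\Z^3$ is $\chi_b$. The function $u$ is bounded, has compact support, and satisfies $u\ge c\chi_0$ for some $c>0$. The $v_b$ are independent and identically distributed. Their density is bounded, and its support is a subset of $[0,1]$ containing $0$. Our only other hypothesis concerns the atom without the field.

\medskip
\noindent\textbf{Hypothesis (L).} \emph{The number $E_0>0$ is such that, for all $f\in C_c^\infty((-\infty,E_0))$ and $q>0$,}
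\[
\Ex\,\sup_{t\in\R}\big\|\chi_b\,e^{-ith}f(h)\chi_0\big\|\le C_{f,q}\,(1+|b|)^{-q},\qquad b\in\Z^3 .
\]

\begin{remark}\leavevmode
\begin{itemize}
\item The operator \eqref{H} is the Hamiltonian of \cite{FFS} with a random potential added. In polar coordinates, the form factor $|\vec k|^{1/2}$ of the electric field becomes $\omega^{3/2}$. We use a Gaussian ultraviolet cut-off, as in \cite{BFFS}, in place of the sharp one of \cite{FFS}.
\item $H$ is self-adjoint on $D(\pp^2)\cap D(H_f)$. Almost surely $\inf\operatorname{spec}H\le\inf\operatorname{spec}h=0$, so the spectral subspaces considered below are non-trivial.
\item Under our assumptions on the potential, (L) always holds for some $E_0>0$. It holds for any prescribed $E_0$ if $u$ is multiplied by a large constant. See \cite{CH,GK1,GK3}.
\end{itemize}
\end{remark}

Localization has been extended from one particle to a fixed number of interacting particles \cite{AW,CS}. For a quantized field, the closest result that we know is due to Mavi and Schenker \cite{MS}. They prove localization at small hopping in the disordered Holstein model. There the bosons have a single positive frequency and do not propagate, so the energy controls their number. In the opposite direction, Fr\"ohlich and Schenker \cite{FSch} show that arbitrarily weak thermal noise, modelled by a Lindblad generator, turns localization into diffusion. For massless photons, the motion in a slowly varying potential is described over long but finite times in \cite{BCFFS}, and the dynamics of an immobile atom is described for all times in \cite{DGK}. We are not aware of an earlier proof of absence of diffusion for a particle in a random potential coupled to a propagating quantized field.

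\begin{theorem}\label{main}
Assume (L), and let $0<E<\min(E_0,m/2)$. There is $\lambda_c>0$ such that the following holds for $|\lambda|\le\lambda_c$ and $f\in C_c^\infty((-\infty,E))$.
\begin{enumerate}
\item[(i)] For all $r\ge0$,
\[
\Ex\,\sup_{t\in\R}\frac{\big\|\one(|x|\ge r)\,e^{-itH}f(H)\chi_0\big\|}{1+|t|}\le C_f\exp\big(-\tfrac12r^{1/250}\big).
\]
\item[(ii)] For all $q\ge1$ and $t\ge2$,
\[
\Ex\,\sup_{|s|\le t}\big\|\,|x|^q\,e^{-isH}f(H)\chi_0\big\|^2\le C_{f,q}\,(\log t)^{500q}.
\]
\item[(iii)] Almost surely, every $\psi\in\operatorname{Ran}\one(H<E)$ satisfies
\[
\lim_{|t|\to\infty}\big\|\one\big(|x|\ge(\log|t|)^{251}\big)\,e^{-itH}\psi\big\|=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item By (ii), the diffusion constant and all transport exponents vanish.
\item The norms in (i) and (ii) are operator norms on $\mathcal H$. The initial state may contain any number of photons, including photons aimed at the atom that arrive at arbitrarily late times.
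\item We do not expect a bound that is uniform in $t$. The golden rule suggests that the atom can emit a photon and drop into a deeper trap at distance $r$, at a rate exponentially small in $r$. This is the zero-temperature version of Mott's hopping \cite{Mo}, and it would make logarithms unavoidable. We do not prove a lower bound, and we have not optimized the exponent $250$.
\item The condition $E<m/2$ keeps the atom slower than light. It corresponds to the condition $|\vec p\,|<m$ of \cite{FFS}.
\item The only property of $D$ that we use is $\|D\|\le1$. With $D=1$, the theorem covers the acoustic polaron with deformation potential coupling.
\end{itemize}
\end{remark}

\subsection{Outline of the proof}

\subsubsection{An induction on time scales}
We show that, if the atom needs a time $N^{1000}$ to travel a distance $N$, then it needs a time $e^N$ to travel a distance $N^{250}$ (Theorem \ref{step}). This statement can be iterated. The first scale follows from (L) by perturbation theory in $\lambda$ (Section \ref{first}). The framework is the multiscale analysis of \cite{FS}, and the idea that slow transport improves itself is that of Germinet and Klein \cite{GK4}. The usual input, a Wegner estimate, is false here: even if the atom is confined to a box, the spectrum is a half-line.

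\subsubsection{Hard photons}
At scale $N$ we call a photon hard if its frequency exceeds $\sigma=N^{-230}$. There are $O(1/\sigma)$ hard photons, because the energy is finite. The pull-through formula therefore reduces the problem to expectations, in the vacuum of the hard photons, of products of $O(1/\sigma)$ resolvents. It is enough that each factor moves the atom by a power of $N$.

\subsubsection{The resolvent without radiation}
A hard photon that has left the atom never returns, so it does not contribute to such an expectation. We may thus delete the states containing a distant hard photon at regular time intervals. The evolution over one interval becomes a contraction $M$, which resembles the evolution between two jumps in the theory of open systems \cite{Da}. A positive commutator estimate shows that $M$ factors through the hard vacuum, up to an error $O(\lambda)$. In the hard vacuum there are effectively finitely many states per unit volume, and spectral averaging takes the place of the Wegner estimate.

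\subsubsection{Soft photons}
We have no useful bound on the number of soft photons, and over a time $e^N$ their interaction with the atom is not a small perturbation. However, their total energy $S$ changes very little over one interval. We treat $S$ as a fourth coordinate of the atom. With high probability, every point $(x,S)$ is enclosed by a thick wall on which $M$ has norm at most $1/2$. The atom cannot cross this wall in time $e^N$.

\section{Spectral tools}\label{tools}

\subsection{Finite volume Hamiltonians}

\subsubsection{Notation and standard bounds}
We fix $E_1\in(0,m/2)$. The constants $C,c>0$ may depend on $E_1$, $m$, $\omega_0$, $u$ and the law of $v_0$, but not on $\lambda$ or on the scale $N$. We always assume that $|\lambda|$ is small and that $N$ is large, in terms of these data only.

Let $\Lambda_L(b)=\{x:|x-b|<L\}$. For a cube $\Lambda$, or for $\Lambda=\R^3$, let $H_\Lambda$ be \eqref{H} with the atom confined to $\Lambda$ by Dirichlet conditions, and let $R_\Lambda(z)=(H_\Lambda-z)^{-1}$. The field is not confined.

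If $g$ is replaced by a function $f(\omega)$ in \eqref{HI}, the creation and annihilation parts $a^\sharp(f)$ of the resulting operator obey
\begin{equation}\label{rel}
\|a^\sharp(f)(H_f+1)^{-1/2}\|\le C\,\|(1+\omega^{-1/2})f\|_{L^2(d\omega)} .
\end{equation}
Completing the square gives
\begin{equation}\label{lower}
H_\Lambda-\frac{\pp^2}{2m}\ge\frac12H_f-C\lambda^2\ge\frac12H_f-\frac12 .
\end{equation}
Taking the real part of $\langle\xi,(H_\Lambda-z)\xi\rangle$, we deduce that
\begin{equation}\label{apriori}
\|\pp R_\Lambda(z)\|+\|(H_f+1)^{1/2}R_\Lambda(z)\|\le\frac{C}{\min(1,|\Im z|)},\qquad\Re z\le m/2 .
\end{equation}

A \emph{cut-off} is a smooth function $\theta(x)\in[0,1]$ whose first and second derivatives are bounded by a numerical constant. Let $U$ be the set of points within distance $1$ of $\operatorname{supp}\nabla\theta$. If $\xi\in D(H_\Lambda)$, $\Re z\le m/2$ and $\one_U(H_\Lambda-z)\xi=0$, then
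\begin{equation}\label{cacc}
\|[H_\Lambda,\theta]\xi\|\le C\|\one_U\xi\| .
\end{equation}
To see this, take a cut-off $\theta_1$ supported in $U$ and equal to $1$ near $\operatorname{supp}\nabla\theta$. Then $\langle\theta_1\xi,(H_\Lambda-\Re z)\theta_1\xi\rangle=\|(\nabla\theta_1)\xi\|^2/2m$, and \eqref{lower} gives $\|\pp\,\theta_1\xi\|\le C\|\one_U\xi\|$.

\subsubsection{Good boxes}
Let $Z(\eta,E)=\{z:\Re z\le E,\ |\Im z|\ge\eta\}$.

\begin{definition}[Good box]\label{good}
The box $\Lambda_L(b)$, $b\in\Z^3$, is $(\eta,E)$-good if
\[
\|\one(|x-b|\ge L/2)\,R_{\Lambda_L(b)}(z)\chi_b\|\le\eta\qquad\text{for all }z\in Z(\eta,E).
\]
The probability that it is not $(\eta,E)$-good is denoted by $\pi(L,\eta,E)$.
\end{definition}

By translation covariance, this probability does not depend on $b$. It is non-increasing in $\eta$ and non-decreasing in $E$.

\begin{lemma}\label{gri}
Let $L\ge20$ and $E\le m/2$. If $\Lambda_L(b)\subset\Lambda$ is $(\eta,E)$-good and $z\in Z(\eta,E)$, then
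\[
R_\Lambda(z)\chi_b=Q-R_\Lambda(z)W,
\]
where $Q$ and $W$ map into functions supported in $\Lambda_L(b)$, and $\|W\|\le C\eta$.
\end{lemma}

\begin{proof}
Let $\theta$ be a cut-off supported in $\Lambda_L(b)$ and equal to $1$ for $|x-b|\le L/2+2$. Put $Q=\theta R_{\Lambda_L(b)}(z)\chi_b$ and $W=[H_\Lambda,\theta]R_{\Lambda_L(b)}(z)\chi_b$. Then $(H_\Lambda-z)Q=\chi_b+W$, and \eqref{cacc} bounds $W$.
\end{proof}

\subsection{Soft and hard photons}

\subsubsection{Parameters}
To a large real number $N$ we associate
\begin{equation}\label{param}
L=N^{250},\qquad\sigma=N^{-230},\qquad\nu=\frac{\sigma}{N^2},\qquad n=\Big\lceil\frac{N^2}{\sigma}\Big\rceil,\qquad\ell=\frac{Nn}{\sigma}.
\end{equation}
Hard photons will be deleted at distance $\ell$, at time intervals of about $n/\nu$. Note that
\begin{equation}\label{param2}
\ell\nu=n/N,\qquad\nu/n\ge N^{-465},\qquad|\hat k\cdot x|\le\ell/2\quad\text{for }x\in\Lambda_L(0).
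\end{equation}

\subsubsection{The radial position of a photon}
We regard $L^2(\R_+\times\Sigma)$ as a subspace of $L^2(\R\times\Sigma)$ and introduce $y=i\partial_\omega$ on the larger space, as in \cite{JP,Ge}. In the representation $\check f(y)=(2\pi)^{-1/2}\int e^{i\omega y}f(\omega)\,d\omega$, the operator $e^{-it\omega}$ is the translation to the right by $t$.

Let $\kappa(\omega)$ be the distribution function of a sum of $n$ independent random variables, each uniform on $[0,\sigma/n]$. We set
\[
\kappa_1(\omega)=\kappa(\omega-\sigma),\qquad\kappa_2(\omega)=\kappa(\omega-2\sigma),\qquad g_{\rm h}=\kappa_2\,g,\qquad g_{\rm s}=(1-\kappa_2^2)^{1/2}g .
\]
Thus $g_{\rm s}$ is supported in $[0,3\sigma]$, and $g_{\rm h}$ is supported in $[2\sigma,\infty)$, where $\kappa_1=1$. The following lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{cut}
We have $\|(1+|y|)\check g_{\rm h}\|\le C$ and $\|\one(|y|>\ell/2)\check g_{\rm h}\|\le e^{-n}$. For all $r>0$,
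\[
\|\one(|y|>r+\ell)\,\kappa_1(\omega)\,\one(|y|\le r)\|\le e^{-n}.
\]
\end{lemma}

\subsubsection{Two species of photons}\label{double}
Consider the model with two independent fields. The soft field has one-photon space $L^2((0,3\sigma)\times\Sigma)$ and form factor $g_{\rm s}$. The hard field has one-photon space $L^2((\sigma,\infty)\times\Sigma)$ and form factor $g_{\rm h}$. The isometry $f\mapsto((1-\kappa_2^2)^{1/2}f,\kappa_2f)$ intertwines the groups $e^{it\omega}$ and maps $g$ to $(g_{\rm s},g_{\rm h})$. The two-field Hamiltonian is therefore unitarily equivalent to
\[
H_\Lambda\otimes1+1\otimes H_f',
\]
where $H_f'\ge0$ is the free field energy over the orthogonal complement of the range of this isometry. The unitary acts on the photons only. Now $0$ is an eigenvalue of $H_f'$, and $Z(\eta,E)-s\subset Z(\eta,E)$ for $s\ge0$. Hence a box is $(\eta,E)$-good for one model if and only if it is so for the other.

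\emph{In the rest of this section and in Section \ref{iter}, $H$ is the two-field Hamiltonian in the box $\Lambda_L(0)$, $\mathcal H$ is its Hilbert space, and $R(z)=(H-z)^{-1}$.} The bounds \eqref{rel}--\eqref{cacc} and Lemma \ref{gri} remain valid, with $H_f$ the energy of both fields. We write $S$ for the energy of the soft field and $\cN$ for the number of hard photons, so that $\cN\le H_f/\sigma$. We set $P_\Omega=\one(\cN=0)$. This projection acts trivially on the soft field.

\subsubsection{The pull-through formula}
From now on $a(k)$ annihilates a hard photon. We view $a$ as a map from $D(\cN^{1/2})$ to $\mathcal H\otimes L^2(\R\times\Sigma)$, with $\|a\psi\|=\|\cN^{1/2}\psi\|$. Define $(G\psi)(k)=g_{\rm h}(\omega)e^{-i\omega\hat k\cdot x}D(\hat k,\alpha)\psi$. In the $y$-representation, $G$ is multiplication by $\check g_{\rm h}(Y)D$, where
\[
Y=y-\hat k\cdot x .
\]
We think of the photon as incoming if $Y<0$ and as outgoing if $Y>0$. Lemma \ref{cut} and \eqref{param2} give
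\begin{equation}\label{G}
\|(1+|Y|)G\|\le C,\qquad\|\one(|y|>\ell)G\|\le Ce^{-n}.
\end{equation}
With $\bH=H+\omega$, the pull-through formula (see e.g. \cite{BFS}) reads
\begin{equation}\label{pull}
aR(z)=(\bH-z)^{-1}\big(a-\lambda GR(z)\big)\qquad\text{on }D(\cN^{1/2}).
\end{equation}

\subsection{The resolvent without radiation}

\subsubsection{Definition}
Let $\cZ(E)=\{z:\Re z\le E,\ e^{-N}\le\Im z\le\nu\}$. For $z\in\cZ(E_1)$ we set
\[
T=-i\nu R(z+i\nu),\qquad F=T^n,\qquad\varrho=\frac{\nu}{\nu+\Im z}.
\]
Then $\|T\|\le\varrho$, $\varrho\ge1/2$ and $(1-\varrho)^{-1}\le e^N$. Moreover
\begin{equation}\label{Rsum}
R(z)=\frac i\nu\sum_{K\ge1}T^K=\frac i\nu\sum_{l=1}^nT^l\,\big(1+F+F^2+\cdots\big).
\end{equation}
On the hard one-photon space we introduce $j=\kappa_1(\omega)\one(|y|\le\ell)\kappa_1(\omega)$. It satisfies $0\le j\le1$ and, by Lemma \ref{cut},
\begin{equation}\label{jloc}
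\|\one(|y|>2\ell)\,j^{1/2}\|\le e^{-n},\qquad\|\one(|y|>3\ell)\,\kappa_1j\|\le2e^{-n}.
\end{equation}
Let $\Gamma(j)$ act as $j\otimes\cdots\otimes j$ on the hard photons; such localization operators are familiar from \cite{DG}. We set $J=\Gamma(j^{1/2})$. This is a contraction that commutes with $x$, $S$ and $\cN$.

\begin{definition}[Resolvent without radiation]
For $z\in\cZ(E_1)$, let $M=JFJ$ and
\begin{equation}\label{Rtilde}
\widetilde R(z)=\frac i\nu\sum_{l=1}^nT^l\,\big(1+F+FJ(1-M)^{-1}JF\big).
\end{equation}
\end{definition}

In other words, $\widetilde R(z)$ is obtained from \eqref{Rsum} by inserting $\Gamma(j)=J^2$ between any two consecutive factors $F$. Note that $\|(1-M)^{-1}\|\le e^N$.

Let $\bT=-i\nu(\bH-z-i\nu)^{-1}$. Formula \eqref{pull} becomes
\begin{equation}\label{pullT}
aT=\bT a-\frac{i\lambda}{\nu}\bT GT,\qquad aT^*=\bT^*a+\frac{i\lambda}{\nu}\bT^*GT^* .
\end{equation}
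We also have
\begin{equation}\label{gamma}
\bT^l=\int_0^\infty\frac{\nu^lt^{l-1}}{(l-1)!}\,e^{-\nu t}\,e^{-it(H-z)}\otimes e^{-it\omega}\,dt .
\end{equation}
Thus $\bT^l$ moves $y$ to the right, and its adjoint moves $y$ to the left. For $n/3\le l\le n$, the contribution of $t\le4\ell$ to \eqref{gamma} has norm at most
\begin{equation}\label{delay}
(4\ell\nu)^l/l!\le(12e/N)^{n/3}\le(2e)^{-n}\le\varrho^ne^{-n}.
\end{equation}

\subsubsection{Vacuum expectations are almost unchanged}
A \emph{chain of length $p$} is a product
\[
\cC=R(z_0)B_1R(z_1)\cdots B_pR(z_p),
\]
where the $z_i\in\cZ(E_1)$ have the same imaginary part, and each $B_i$ is a $2\times2$ matrix function of $x$ of norm at most $1$. Replacing every $R$ by $\widetilde R$ gives an operator $\widetilde\cC$.

\begin{lemma}\label{insert}
For every chain of length $p\ge0$, $\ \|P_\Omega(\cC-\widetilde\cC)P_\Omega\|\le e^{5N(p+1)-n}$.
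\end{lemma}

\begin{proof}
Expand each resolvent by \eqref{Rsum}. A term is labelled by the powers $K_0,\dots,K_p\ge1$ of the operators $T=T(z_i)$, and its prefactor has modulus $\nu^{-p-1}$. Let $K=\sum_iK_i$. The corresponding term of $\widetilde\cC$ contains at most $K$ insertions $\Gamma(j)$. We remove them one at a time, starting from the right. In a matrix element between unit vectors $\phi_0,\psi_0\in\operatorname{Ran}P_\Omega$, each removal produces an error
\[
\langle\phi,(1-\Gamma(j))\psi\rangle=\int_0^1\big\langle a\phi,\big(\Gamma(j_s)\otimes(1-j)\big)a\psi\big\rangle\,ds,\qquad j_s=j+s(1-j).
\]
Here $\psi$ is obtained from $\psi_0$ by applying some $B_i$ and $K'$ factors $T$. The vector $\phi$ is obtained from $\phi_0$ by applying some $B_i^*$, some $\Gamma(j)$, and $K''=K-K'$ factors $T^*$. The last operator applied in forming $\phi$ is a full factor $F^*$.

We move $a$ to the right, using \eqref{pullT}, the identity $a\Gamma(j)=(\Gamma(j)\otimes j)a$, and $a\psi_0=a\phi_0=0$. This writes $a\psi$ and $a\phi$ as sums of at most $K$ terms, each containing one factor $\lambda\nu^{-1}G$. Hence
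\[
\|a\psi\|\le CK\nu^{-1}\varrho^{K'},\qquad\|a\phi\|\le CK\nu^{-1}\varrho^{K''}.
\]
In $a\psi$, only operators $\bT$ and $B_i$ stand to the left of $G$. They commute with $\omega$ and preserve the property of being supported in $y\ge-\ell$. So $\kappa_1a\psi=a\psi$ and, by \eqref{G},
\[
\|\one(y<-\ell)\,a\psi\|\le CK\nu^{-1}\varrho^{K'}e^{-n}.
\]
We claim that, similarly,
\[
\|\one(y>\ell)\,\kappa_1a\phi\|\le CK\nu^{-1}\varrho^{K''}e^{-n}.
\]
For terms with no factor $j$ to the left of $G$, the argument is the same. In the other terms, commute $\kappa_1$ up to the leftmost factor $j$. By \eqref{jloc}, we may restrict the range of $\kappa_1j$ to $|y|\le3\ell$. A factor $(\bT^*)^n$ stands to its left, and by \eqref{delay} we may restrict it to translations by at least $4\ell$. What remains is supported in $y\le-\ell$. This proves the claim.

Since $(1-j)a\psi=\kappa_1\one(y<-\ell)a\psi+\kappa_1\one(y>\ell)a\psi$, each error is at most $CK^2\nu^{-2}\varrho^Ke^{-n}$. Finally, $K\le(p+1)\prod_iK_i$ and $\sum_{l\ge1}l^3\varrho^l\le6e^{4N}$. The total error is thus at most $C(p+1)^3\nu^{-2}(6e^{4N}/\nu)^{p+1}e^{-n}$, which gives the lemma.
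\end{proof}

\subsubsection{Factorization through the vacuum}
The next lemma says that a subluminal atom produces few incoming photons. It is proved in Appendix \ref{appB} by a positive commutator argument. The use of radial translations for such estimates goes back to \cite{HS}, and the use of the subluminal speed of the particle to \cite{FGS}.

\begin{lemma}\label{mourre}
Let $z\in\cZ(E_1)$, $\psi\in D(\cN^{1/2})$ and $\|\psi\|\le1$. Then
\[
\sum_{l=1}^n\big\|\one(Y<0)\big(aT^l-\bT^la\big)\psi\big\|^2+\sum_{l=1}^n\big\|\one(Y>0)\big(aT^{*l}-\bT^{*l}a\big)\psi\big\|^2\le C\lambda^2n .
\]
\end{lemma}

\begin{lemma}\label{vac}
Let $z\in\cZ(E_1)$ and $\|\psi\|\le1$. Then
\[
\|M\psi\|\le\max_{1\le l\le n}\|P_\Omega T^lJ\psi\|+C|\lambda|+C/N .
\]
The same holds with $M^*,T^*$ in place of $M,T$.
\end{lemma}

\begin{proof}
We estimate $\langle\phi,M\psi\rangle$ for $\|\phi\|\le1$. By \eqref{apriori}, $\|\cN^{1/2}T^\sharp\|\le C\sigma^{-1/2}$, where $T^\sharp$ is $T$ or $T^*$. Hence $\|T^\sharp\one(\cN>\sigma^{-2})\|\le C\sigma^{1/2}$. At the price of an error $C\sigma^{1/2}$ on both sides, we may assume that $\phi,\psi\in\operatorname{Ran}\one(\cN\le\sigma^{-2})$.

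For $n/3\le l\le2n/3$ let $\psi_l=T^lJ\psi$ and $\phi_l=(T^*)^{n-l}J\phi$. Then $\langle\phi,M\psi\rangle=\langle\phi_l,\psi_l\rangle$. We have $aJ\psi=(J\otimes j^{1/2})a\psi$ with $\|a\psi\|\le\sigma^{-1}$, and $y\ge2\ell$ implies $Y>0$. So \eqref{jloc} and \eqref{delay} give
\[
\|\one(Y<0)\bT^laJ\psi\|\le2\sigma^{-1}e^{-n},
\]
and likewise $\|\one(Y>0)(\bT^*)^{n-l}aJ\phi\|\le2\sigma^{-1}e^{-n}$. By Lemma \ref{mourre}, there is therefore an $l$ in this range such that
\[
\|\one(Y<0)a\psi_l\|+\|\one(Y>0)a\phi_l\|\le C|\lambda|+C/N .
\]
The left side bounds the modulus of
\[
\langle\phi_l,(1-P_\Omega)\psi_l\rangle=\big\langle a\phi_l,(\cN+1)^{-1}\big(\one(Y<0)+\one(Y>0)\big)a\psi_l\big\rangle,
\]
because $\|(\cN+1)^{-1}a\|\le1$ and $Y$ commutes with $\cN$. The remaining term $\langle\phi_l,P_\Omega\psi_l\rangle$ is bounded both by $\|P_\Omega\psi_l\|$ and by $\|P_\Omega\phi_l\|$. This gives the two assertions.
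\end{proof}

\section{The first scale}\label{first}

This is the only place where (L) is used.

\begin{lemma}\label{init}
Assume (L), and let $E_1<E_0$. There is $N_1$ such that
\[
\pi(N,N^{-1000},E_1)\le N^{-1000}\qquad\text{whenever }N\ge N_1\text{ and }|\lambda|\le N^{-3001}.
\]
\end{lemma}

\begin{proof}
Let $\eta=N^{-1000}$ and
\[
X=\sup_{z\in Z(\eta,E_1)}\|\one(|x|\ge N/8)(h-z)^{-1}\chi_0\| .
\]
Choose $f\in C_c^\infty((-\infty,E_0))$ equal to $1$ near $[0,E_1]$. On $[0,\infty)$, the $l$-th derivative of $s\mapsto(1-f(s))/(s-z)$ is $O((1+s)^{-1-l})$, uniformly in $\Re z\le E_1$. By the Helffer--Sj\"ostrand formula and the Combes--Thomas estimate \cite{GK2}, $\|\chi_b(1-f(h))(h-z)^{-1}\chi_0\|\le C_q(1+|b|)^{-q}$ for all $q$, uniformly in $z$ and in the potential. To treat $f(h)(h-z)^{-1}$, we write the resolvent as a time integral and apply (L). We obtain $\Ex X\le C_q\eta^{-1}N^{-q}$ for all $q$.

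Let $\Lambda=\Lambda_N(0)$, and let $\theta$ be a cut-off equal to $1$ for $|x|\le N/4$ and to $0$ for $|x|\ge N/3$. Then
\[
(h_\Lambda-z)^{-1}\chi_0=\theta(h-z)^{-1}\chi_0-(h_\Lambda-z)^{-1}[h,\theta](h-z)^{-1}\chi_0 .
\]
The bound \eqref{cacc} also holds for $h$. It gives $\|\one(|x|\ge N/2)(h_\Lambda-z)^{-1}\chi_0\|\le C\eta^{-1}X$ on $Z(\eta,E_1)$. By Markov's inequality, this is at most $\eta/2$ with probability at least $1-\eta$, if $N$ is large.

At $\lambda=0$, $R_\Lambda(z)$ is a direct integral of operators $(h_\Lambda+s-z)^{-1}$ with $s\ge0$, so it obeys the same bound. By \eqref{rel} and \eqref{apriori}, the interaction changes $R_\Lambda(z)$ by at most $C|\lambda|\eta^{-2}\le\eta/2$.
\end{proof}

\section{Passing from one scale to the next}\label{iter}

This section proves the induction step. The essential point is that the bound on $\lambda$ does not depend on the scale.

\begin{theorem}\label{step}
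Let $0<E_1<m/2$. There are $\lambda_1>0$ and $N_2$ such that, for $|\lambda|\le\lambda_1$, $N\ge N_2$ and $E\le E_1$,
\[
\pi(N,N^{-1000},E)\le N^{-1000}\quad\Longrightarrow\quad\pi(N^{250},e^{-N},E-1/N)\le e^{-N}.
\]
\end{theorem}

We assume the inequality on the left and write $\cZ=\cZ(E-1/N)$. In addition to \eqref{param}, we use
\[
\rho=N^8,\qquad\Delta=N^{-102},\qquad\delta=N^{-115}.
\]
We will define two events $\mathcal A_1$ and $\mathcal A_2$, each of probability at least $1-e^{-2N}$, and show that $\Lambda_L(0)$ is $(e^{-N},E-1/N)$-good on their intersection.

\subsection{Propagation over one time interval}
Call a site $b$ bad if $\Lambda_N(b)\subset\Lambda_L(0)$ and $\Lambda_N(b)$ is not $(N^{-1000},E)$-good. Let $\mathcal A_1$ be the event that there are no $\lceil N\rceil$ bad sites at mutual distances larger than $3N$. By independence, its complement has probability at most $(CL^3N^{-1000})^{\lceil N\rceil}\le e^{-2N}$.

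\begin{lemma}\label{decay}
On $\mathcal A_1$, for $\zeta\in Z(N^{-465},E)$, $|b_0|\le L/2$ and $r\ge N^3$,
\[
\|\one(|x-b_0|\ge r)R(\zeta)\chi_{b_0}\|\le e^{-r/N^2}.
\]
\end{lemma}

\begin{proof}
Let $\xi=R(\zeta)\chi_{b_0}\psi$ with $\|\psi\|=1$, and put $U(r)=\|\one(|x-b_0|\ge r)\xi\|$. Let $r\le L/4$ be a positive multiple of $2N$ such that no site $b$ with $\big||b-b_0|-r\big|\le3$ is bad. For these sites, the adjoint of the identity in Lemma \ref{gri}, taken at $\bar\zeta$, gives
\[
\|\chi_b\xi\|\le CN^{-1000}\,U(r+1-2N).
\]
Let $\theta$ be a cut-off equal to $0$ for $|x-b_0|\le r-1$ and to $1$ for $|x-b_0|\ge r+1$. Then $\theta\xi=R(\zeta)[H,\theta]\xi$, and \eqref{cacc} yields
\[
U(r+1)\le CN^{465}L^{3/2}N^{-1000}\,U(r+1-2N)\le e^{-1}U(r+1-2N).
\]
On $\mathcal A_1$, the bad sites are covered by fewer than $N$ cubes of radius $3N$. So at most $5N$ multiples of $2N$ are excluded. Since $U$ is non-increasing, we get, for all $r$,
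\[
U(r)\le N^{465}\exp\big(5N+2-\min(r,L/4)/(2N)\big).
\]
This implies the assertion for $N^3\le r\le2L$. For $r>2L$ we have $U(r)=0$.
\end{proof}

\begin{lemma}\label{band}
Let $z\in\cZ$, and let $A$ be one of $T^l$, $T^{*l}$ $(1\le l\le n)$, $M$, $M^*$. On $\mathcal A_1$,
\begin{align}
\|\one(|x-b|\ge r)A\chi_b\|&\le e^{-r/N^2}&&(|b|\le L/2,\ r\ge N^3),\label{bandx}\\
\|\one(S\ge s+d)\,A\,\one(S\le s)\|&\le Cn\,e^{-N^{107}d}&&(s\in\R,\ d>0).\label{bandS}
\end{align}
\end{lemma}

\begin{proof}
Since $J$ commutes with $x$ and $S$, it suffices to treat $T^l$ and $T^{*l}$. Let $\zeta_0=z+i\nu$. Then
\[
T^l=\frac{(-i\nu)^l}{2\pi i}\oint_{|\zeta-\zeta_0|=\nu(1-1/n)}\frac{R(\zeta)}{(\zeta-\zeta_0)^l}\,d\zeta .
\]
On this circle $\Re\zeta\le E$ and $\Im\zeta\ge\nu/n\ge N^{-465}$. The scalar factors have total mass $\nu(1-1/n)^{1-l}\le e\nu\le1$. So \eqref{bandx} follows from Lemma \ref{decay}.

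For imaginary $\beta$, the operator $H(\beta)=e^{\beta S}He^{-\beta S}$ is obtained from $H$ by multiplying $g_{\rm s}$ by $e^{\beta\omega}$ in the creation term and by $e^{-\beta\omega}$ in the annihilation term. This extends to an analytic family for complex $\beta$. For $|\beta|\le N^{107}$, \eqref{rel} gives
\[
\|(H(\beta)-H)(H_f+1)^{-1/2}\|\le C|\beta|\sigma^{5/2}\le CN^{-468}.
\]
By \eqref{apriori} and a Neumann series, $\|(H(\beta)-\zeta)^{-1}\|\le2n/\nu$ on the circle. Between vectors on which $S$ is bounded, $(H(\beta)-\zeta)^{-1}$ coincides with $e^{\beta S}R(\zeta)e^{-\beta S}$, by analytic continuation. Taking $\beta=N^{107}$ proves \eqref{bandS}. For $T^{*l}$ we use the conjugate circle.
\end{proof}

\subsection{Resonant cells}

\subsubsection{Definition and probability of resonances}
By \eqref{apriori}, there is a constant $C_0$ with $\|\pp T^\sharp\|\le C_0$. Let $\Pi_b$ be the spectral projection, for the interval $[0,64C_0^2]$, of the Neumann Laplacian on the unit cube centered at $b$. Let $P_b=\Pi_bP_\Omega$. Let $K_b$ be the Hamiltonian of the atom in the box $\Lambda_{N^4}(b)$ together with the hard field only. On the Hilbert space of $K_b$, the projection $P_b$ has a finite rank that does not depend on $N$. So
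\[
\mu_b(I)=\operatorname{Tr}\big(P_b\,\one(K_b\in I)\,P_b\big)
\]
is a measure of mass at most $C$. It is supported in $[-1/2,\infty)$.

We use spectral averaging \cite[Section 4]{CH}: if $A$ is self-adjoint, $V$ and $B$ are bounded and non-negative, and $V\ge cB^2$, then
\[
\Big\|\int_0^1B\,\one(A+vV\in I)\,B\,dv\Big\|\le Cc^{-1}|I|
\]
for every interval $I$. Taking $v=v_b$, $V=u(\cdot-b)$ and $B=\chi_b$, we obtain
\begin{equation}\label{wegner}
\Ex\,\mu_b(I)\le C|I| .
\end{equation}

\begin{definition}[Resonant cell]
Let $I_i=[i\Delta,(i+1)\Delta)$, $i\in\Z$. The cell $(b,i)$ is the product of the unit cube centered at $b$ with $I_i$. It is resonant if $\mu_b(I_{i-1}\cup I_i\cup I_{i+1})>N^{-26}$. The site $b$ is $i$-exceptional if $(b,i')$ is resonant for some $i'$ with $|i'-i|\le N^{51}$.
\end{definition}

We call a site $b_0$ inner if $|b_0|\le L/3+1$, and an index $i$ relevant if $I_i$ meets $[-2,m/2]$. Let $\mathcal A_2$ be the following event: for every inner $b_0$ and every relevant $i$, the set $\{b:|b-b_0|\le\rho\}$ does not contain $\lceil N\rceil$ $i$-exceptional sites at mutual distances larger than $3N^4$.

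By \eqref{wegner}, a given site is $i$-exceptional with probability at most $CN^{51}N^{26}\Delta=CN^{-25}$. For sites at mutual distances larger than $3N^4$, these events are independent. The complement of $\mathcal A_2$ thus has probability at most
\[
CL^3\Delta^{-1}\,(C\rho^3N^{-25})^{\lceil N\rceil}=CL^3\Delta^{-1}\,(C/N)^{\lceil N\rceil}\le e^{-2N}.
\]
Neither $\mathcal A_1$ nor $\mathcal A_2$ depends on $z$. From now on we work on $\mathcal A_1\cap\mathcal A_2$.

\subsubsection{The vacuum amplitude on non-resonant cells}
For $z\in\cZ$, the energy left to the atom and the hard field is $\Re z-S$. We truncate it and set
\[
\cE=\max(\Re z-S,-2).
\]
For a Borel set $B\subset\R^3\times\R$, let $\one_B$ be the joint spectral projection of $(x,\cE)$.

\begin{lemma}\label{nonres}
Let $b_0$ be inner, and let $B$ be contained in a union of non-resonant cells $(b,i)$ with $|b-b_0|\le\rho$. Then $\|\one_BP_\Omega T^\sharp\|\le1/4$ for all $z\in\cZ$.
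\end{lemma}

\begin{proof}
We treat $T$; for $T^*$, conjugate all spectral parameters. Enlarging $B$, we may assume that $\one_B=\sum_{|b-b_0|\le\rho}\chi_b\,e_b$, where $e_b$ is the sum of the projections $\one(\cE\in I_i)$ over the non-resonant cells $(b,i)$. By the choice of $\Pi_b$,
\[
\sum_b\|(\chi_b-\Pi_b)e_bP_\Omega T\psi\|^2\le(8C_0)^{-2}\|\pp T\psi\|^2\le\|\psi\|^2/64 .
\]
There are at most $CN^{24}$ sites $b$ in the sum. It therefore suffices to prove that $\|e_bP_bT\|\le CN^{-13}$.

Let $\zeta=\Re z+i\delta$. Since $(H-\zeta)T=-i\nu+(z+i\nu-\zeta)T$ has norm at most $2\delta$,
\[
\|e_bP_bT\|\le2\delta\,\|R(\bar\zeta)P_be_b\| .
\]
We make two replacements on the right. First, let $R_b$ be the resolvent of the two-field Hamiltonian in $\Lambda_{N^4}(b)$. Let $\theta$ be a cut-off supported in this box and equal to $1$ for $|x-b|\le N^4/2$. Then
\[
\theta R(\bar\zeta)\chi_b=R_b(\bar\zeta)\chi_b+R_b(\bar\zeta)[H,\theta]R(\bar\zeta)\chi_b .
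\]
Lemma \ref{decay} and \eqref{cacc} give $\delta\|(R(\bar\zeta)-R_b(\bar\zeta))\chi_b\|\le Ce^{-N^2/3}$. Second, we drop the coupling to the soft field. By \eqref{rel} and \eqref{apriori},
\[
\delta\,\|R_b(\bar\zeta)-(K_b+S-\bar\zeta)^{-1}\|\le C\sigma^{3/2}/\delta\le N^{-13}.
\]
Now $S$ commutes with $K_b$ and $P_b$. Bounding the operator norm by the Hilbert--Schmidt norm at each value of $S$, we get
\[
\delta^2\|(K_b+S-\bar\zeta)^{-1}P_be_b\|^2\le\sup_\epsilon\int\frac{\delta^2\,d\mu_b(s)}{(s-\epsilon)^2+\delta^2}\le\sup_\epsilon\mu_b([\epsilon-\Delta,\epsilon+\Delta])+C\frac{\delta^2}{\Delta^2}.
\]
The supremum is over those $\epsilon$ for which $\max(\epsilon,-2)\in I_i$ with $(b,i)$ non-resonant. For $\epsilon\le-2$ the measure of the interval vanishes. Otherwise it is at most $N^{-26}$. Since $\delta/\Delta=N^{-13}$, the proof is complete.
\end{proof}

\subsection{Localization of the resolvent without radiation}

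\begin{lemma}\label{wall}
Let $z\in\cZ$, let $b_0$ be inner, and let $M^\sharp$ be $M$ or $M^*$. Then
\[
\|\one(|x-b_0|>\rho)(1-M^\sharp)^{-1}\chi_{b_0}\|\le e^{-N^2/3}.
\]
\end{lemma}

\begin{proof}
The two cases are identical, and we treat $M$. Let $i$ be relevant, let $\psi$ be a unit vector supported in the cell $(b_0,i)$, and let $\xi=(1-M)^{-1}\psi$. Then $\|\xi\|\le e^N$.

\smallskip
\noindent\textbf{Step 1.} We construct a wall of non-resonant cells around $(b_0,i)$. Since $\mu_b$ has mass at most $C$, each site carries at most $CN^{26}$ resonant cells. So at most $CN^{50}$ indices occur in resonant cells with $|b-b_0|\le\rho$. Hence there are $i_-<i<i_+$, with $|i_\pm-i|\le N^{51}$, such that $(b,i_\pm)$ is non-resonant for all $|b-b_0|\le\rho$.

Let $l_0=\lceil N^2\rceil$ and $d_0=2\lceil N^4\rceil$. On $\mathcal A_2$, the $i$-exceptional sites with $|b-b_0|\le\rho$ are covered by fewer than $N$ cubes of radius $3N^4$. Since $l_0d_0\le CN^6$ and $\rho=N^8$, there is an integer $r\ge1$, with $r+2l_0d_0\le\rho-1$, such that no site with $r\le|b-b_0|\le r+2l_0d_0$ is $i$-exceptional. For $0\le l\le2l_0$ let
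\[
A_l=\Big\{|x-b_0|<r+ld_0+\tfrac12\Big\}\times\Big[\Big(i_-+1-\frac{l}{2l_0}\Big)\Delta,\ \Big(i_++\frac{l}{2l_0}\Big)\Delta\Big).
\]
Up to null sets, $A_0$ contains the cell $(b_0,i)$, and $A_{2l_0}\setminus A_0$ is a union of non-resonant cells. The spatial faces of consecutive sets are at distance $d_0$, and their faces in the energy direction are at distance $\Delta/(2l_0)$. Lemma \ref{band}, applied to $A$ and to $A^*$, therefore gives
\begin{equation}\label{layers}
\|(1-\one_{A_{l+1}})A\,\one_{A_l}\|+\|\one_{A_l}A\,(1-\one_{A_{l+1}})\|\le e^{-N^2}
\end{equation}
for each operator $A$ listed there.

\smallskip
\noindent\textbf{Step 2.} We show that $\xi$ is small in the middle of the wall. Let $B_l=A_{l_0+l}\setminus A_{l_0-l}$, and let $1\le l\le l_0-2$. If $\phi\in\operatorname{Ran}\one_{B_{l+1}}$ is a unit vector and $1\le l'\le n$, then by \eqref{layers} and Lemma \ref{nonres},
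\[
\|P_\Omega T^{l'}J\phi\|\le\|\one_{B_{l+2}}P_\Omega T\|+2e^{-N^2}\le\tfrac14+2e^{-N^2}.
\]
Lemma \ref{vac} now gives $\|M\one_{B_{l+1}}\|\le1/2$, provided that $\lambda_1$ is small enough. Since $\xi=\psi+M\xi$ and $\one_{B_l}\psi=0$, another use of \eqref{layers} yields
\[
\|\one_{B_l}\xi\|\le\tfrac12\|\one_{B_{l+1}}\xi\|+2e^{N-N^2}.
\]
By iteration, $\|\one_{B_1}\xi\|\le Ce^N2^{-N^2}$.

\smallskip
\noindent\textbf{Step 3.} We have $(1-M)(1-\one_{A_{l_0}})\xi=[M,\one_{A_{l_0}}]\xi$. By \eqref{layers}, the right side has norm at most $2\|\one_{B_1}\xi\|+2e^{N-N^2}$. Hence $\|(1-\one_{A_{l_0}})\xi\|\le Ce^{2N}2^{-N^2}$. Summing over the at most $C/\Delta$ relevant indices completes the proof.
\end{proof}

We turn this into a weighted estimate, which can be applied to products. Let
\[
w(x)=\rho^{-1}\min\big\{(|x|-L/6)_+,\,L/6\big\},\qquad\|A\|_w=\|e^{w}Ae^{-w}\| .
\]

\begin{lemma}\label{weight}
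For all $z\in\cZ$, $\ \|\widetilde R(z)\|_w\le e^{2N}$ and $\|\widetilde R(z)^*\|_w\le e^{2N}$.
\end{lemma}

\begin{proof}
We have $\|A\|_w\le C\sum_b\|e^{w-w(b)}A\chi_b\|$, where the sum has at most $CL^3$ terms. If $b$ is not inner, then $w\le w(b)$. For every $b$, $w(x)-w(b)\le|x-b|/\rho$. So \eqref{bandx} gives $\|T^l\|_w\le CL^3$ for $l\le n$.

Set $Q_b=\one(|x-b|\le\rho)(1-M)^{-1}\chi_b$ if $b$ is inner, and $Q_b=(1-M)^{-1}\chi_b$ otherwise. Then $Q=\sum_bQ_b$ satisfies $\|Q\|_w\le CL^3e^N$. Write $(1-M)Q_b=\chi_b+W_b$. If $b$ is not inner, then $W_b=0$. If $b$ is inner, then $\|W_b\|\le2e^{-N^2/3}$ by Lemma \ref{wall}. Moreover, for $r\ge3\rho$, \eqref{bandx} gives
\[
\|\one(|x-b|\ge r)W_b\|=\|\one(|x-b|\ge r)MQ_b\|\le C\rho^3e^{N}e^{-r/(2N^2)}.
\]
So $\|e^{w-w(b)}W_b\|\le Ce^{-N^2/3}$, and $W=\sum_bW_b$ satisfies $\|W\|_w\le1/2$. It follows that
\[
\|(1-M)^{-1}\|_w=\|Q(1+W)^{-1}\|_w\le CL^3e^N .
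\]
The other factors in \eqref{Rtilde} contribute a power of $N$. The same argument applies to $T^*$ and $M^*$.
\end{proof}

\subsection{Restoring the hard photons}
Let $X=\one(|x|\ge L/3)$, $X'=\one(|x|\le L/6)$ and $n_1=\lceil(m+4)/\sigma\rceil$.

\begin{lemma}\label{hard}
If $z\in\cZ$ or $\bar z\in\cZ$, then
\[
\|\one(\cN\le n_1)\,XR(z)X'\,\one(\cN\le n_1)\|\le e^{-n/2}.
\]
\end{lemma}

\begin{proof}
Let $\beta(l,l',p)$ be the supremum of $\|\one(\cN=l)X\cC X'\one(\cN=l')\|$, where $\cC$ ranges over all chains of length $p$ with $z_i\in\cZ$ and over their adjoints. The weight $w$ vanishes on the support of $X'$ and equals $L/(6\rho)\ge n$ on that of $X$. It commutes with the $B_i$. So Lemmas \ref{insert} and \ref{weight} give
\[
\beta(0,0,p)\le2e^{5N(p+1)-n}.
\]
By \eqref{pull},
\[
a(k)\,\cC=\cC'(k)\,a(k)-\lambda g_{\rm h}(\omega)\sum_{i=0}^p\cC_i(k),
\]
where $\cC'(k)$ has length $p$ and each $\cC_i(k)$ has length $p+1$. These operators belong to the same class as $\cC$, because $\cZ-\omega\subset\cZ$. For $l\ge1$ we have $\|\one(\cN=l)\xi\|=l^{-1/2}\|\one(\cN=l-1)a\xi\|$. Hence, for $l\ge\max(l',1)$,
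\[
\beta(l,l',p)\le(l'/l)^{1/2}\beta(l-1,l'-1,p)+C(p+1)\,\beta(l-1,l',p+1).
\]
The first term is absent if $l'=0$. For $l'>l$ we apply the same argument to $X'\cC^*X$, which exchanges the roles of $l$ and $l'$. Thus $\beta_s(p)=\max_{l+l'\le s}\beta(l,l',p)$ satisfies
\[
\beta_s(p)\le\beta_{s-1}(p)+C(p+1)\,\beta_{s-1}(p+1).
\]
Iterating, we find
\[
\beta_{2n_1}(0)\le(Cn_1)^{2n_1}\max_{p\le2n_1}\beta(0,0,p)\le e^{CN/\sigma-n}.
\]
We sum over $l,l'\le n_1$ and use $n\ge N^2/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Let $z\in Z(e^{-N},E-1/N)$. We must show that $\|\one(|x|\ge L/2)R(z)\chi_0\|\le e^{-N}$ on $\mathcal A_1\cap\mathcal A_2$. If $|\Im z|\ge\nu$, this follows from Lemma \ref{decay}.

Otherwise, let $\Theta=(m/2+2)\one(H_f\le m+4)$. By \eqref{lower}, $H+\Theta\ge m/2+1$. Let $R_+=(H+\Theta-z)^{-1}$. Since $\Theta$ commutes with $x$, the real part of $e^{\varphi}(H+\Theta-z)e^{-\varphi}$ is at least $1/2$ for every real Lipschitz function $\varphi(x)$ with $(\nabla\varphi)^2\le m$. So $\|e^\varphi R_+e^{-\varphi}\|\le2$. We use this Combes--Thomas bound, together with $\|R(z)\|\le e^N$, in the identity
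\[
R(z)=R_++R_+\Theta R_++R_+\Theta R(z)\Theta R_+ .
\]
The result is
\[
\|\one(|x|\ge L/2)R(z)\chi_0\|\le Ce^{N-cL}+C\|\Theta XR(z)X'\Theta\| .
\]
On the range of $\Theta$ we have $\cN\le n_1$. By Lemma \ref{hard}, the right side is less than $e^{-N}$. By Paragraph \ref{double}, the box is then also good for the original model. The probability that $\mathcal A_1$ or $\mathcal A_2$ fails is at most $2e^{-2N}\le e^{-N}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We return to the Hamiltonian \eqref{H} on $\R^3$, with resolvent $R(z)$.

\subsection{Iteration}
Fix $E_1$ with $E<E_1<\min(E_0,m/2)$. Choose $N_0\ge\max(N_1,N_2,20)$ so large that $2/N_0\le E_1-E$, and that $e^{-N}\le(N^{250})^{-1000}$ for all $N\ge N_0$. Let
\[
\lambda_c=\min\big(\lambda_1,(N_0^{250})^{-3001}\big).
\]
For $|\lambda|\le\lambda_c$, Lemma \ref{init} gives the hypothesis of Theorem \ref{step}, at energy $E_1$, for every scale $N_*\in[N_0,N_0^{250}]$. The conclusion of that theorem at scale $N$ implies its hypothesis at scale $N^{250}$, with the energy lowered by $1/N$. Along the sequence $N_*,N_*^{250},\dots$, the total loss of energy is at most $2/N_0$. Every $N\ge N_0$ belongs to such a sequence. Therefore
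\begin{equation}\label{all}
\pi(N^{250},e^{-N},E)\le e^{-N}\qquad\text{for all }N\ge N_0 .
\end{equation}

\subsection{From the resolvent to the dynamics}
It suffices to prove (i) for $r=N^{250}$ with $N\ge N_0$. Let $\eta=e^{-N/2}$ and $f_t(s)=e^{-its}f(s)$. Convolution with the Poisson kernel of width $\eta$ multiplies the Fourier transform $\hat f_t(\tau)$ by $e^{-\eta|\tau|}$. It thus changes $f_t$ by at most $C_f\,\eta(1+|t|)$ in the supremum norm. Hence
\[
\Big\|e^{-itH}f(H)-\frac1{2\pi i}\int f_t(s)\big(R(s+i\eta)-R(s-i\eta)\big)\,ds\Big\|\le C_f\,\eta\,(1+|t|).
\]
If $\Lambda_r(0)$ is $(e^{-N},E)$-good, then Lemma \ref{gri} with $\Lambda=\R^3$ gives
\[
\|\one(|x|\ge r)R(s\pm i\eta)\chi_0\|\le Ce^{-N}/\eta=C\eta\qquad\text{for }s\le E .
\]
On this event the supremum in (i) is at most $C_f\,\eta$. On the complement it is at most $\|f\|_\infty$. So (i) follows from \eqref{all}.

For any bounded operator $A$,
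\[
\big\|\,|x|^qA\big\|^2\le2q\,\|A\|\int_0^\infty r^{2q-1}\|\one(|x|\ge r)A\|\,dr .
\]
We take $A=e^{-isH}f(H)\chi_0$, use the trivial bound for $r\le(4\log t)^{250}$, and use (i) for larger $r$. This proves (ii).

Finally, take a sequence $f_l\in C_c^\infty((-\infty,E))$ with $0\le f_l\le1$ that converges pointwise to $1$ on $(-\infty,E)$. By (i) and translation covariance, almost surely
\[
\sum_{N\in\mathbb N}e^{N/4}\sup_{t\in\R}\frac{\|\one(|x-b|\ge N^{250})e^{-itH}f_l(H)\chi_b\|}{1+|t|}<\infty
\]
for all $l$ and all $b\in\Z^3$. Taking $N=\lceil8\log|t|\rceil$, we obtain (iii) for all vectors $f_l(H)\chi_b\phi$ with $\phi\in\mathcal H$. These vectors span a dense subspace of $\operatorname{Ran}\one(H<E)$, and (iii) follows. \qed

\appendix

\section{Proof of Lemma \ref{cut}}\label{appA}

Cut-off functions built from repeated convolutions are classical; see \cite[Section 1.3]{Ho}. The function $\kappa'$ is the convolution of $n$ copies of $(n/\sigma)\one_{[0,\sigma/n]}$. Placing the derivatives on different factors gives
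\[
\|\kappa^{(l)}\|_\infty\le(2n/\sigma)^l\quad(0\le l\le n),\qquad\Big|\int e^{i\omega y}\kappa'(\omega)\,d\omega\Big|\le\Big(\frac{2n}{\sigma|y|}\Big)^n .
\]
For $\omega\ge2\sigma$ and $l\le n$, Cauchy's estimate on a disc of radius $\sigma$ gives
\[
|g^{(l)}(\omega)|\le C\,l!\,\sigma^{-l}e^{-\omega^2/2}\le C(n/\sigma)^le^{-\omega^2/2}.
\]
By Leibniz' rule, $\|y^n\check g_{\rm h}\|=\|\partial_\omega^ng_{\rm h}\|\le C(3n/\sigma)^n$. Therefore
\[
\|\one(|y|>\ell/2)\check g_{\rm h}\|\le C(6/N)^n\le e^{-n}.
\]
Next, $g$ and $g'$ belong to $L^2(\R_+)$, and $\|\kappa_2'g\|^2\le C\sigma^3\|\kappa'\|_\infty\|\kappa'\|_1\le C\sigma^2n\le C$. This gives $\|(1+|y|)\check g_{\rm h}\|\le C$.

In the $y$-representation, $\kappa_1(\omega)$ is a convolution operator. Away from the origin, its kernel is bounded by $|y|^{-1}(2n/(\sigma|y|))^n$. The integral of this function over $|y|>\ell$ is at most $(2/N)^n\le e^{-n}$. Young's inequality gives the last assertion. \qed

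\section{Proof of Lemma \ref{mourre}}\label{appB}

We begin with the first sum. Let $\zeta=z+i\nu$, $\psi_l=T^l\psi$ and $\Phi_l=(aT^l-\bT^la)\psi$. Then $\Phi_0=0$, $\|\psi_l\|\le1$ and, by \eqref{pullT},
\begin{equation}\label{rec}
(\bH-\zeta)\Phi_l=-i\nu\Phi_{l-1}-\lambda G\psi_l .
\end{equation}
The vectors $\Phi_l$ are supported in $\omega>0$, so they belong to $D(H)\cap D(\omega)$. Smooth bounded functions of $Y$ with bounded derivatives preserve this domain, and they commute with $H-\pp^2/2m$. Recall that $\omega=-i\partial_y$.

For $t\in\R$ and a large constant $B$, define
\[
s_t(Y)=\Big(1-i\,\frac{Y-t}{B}\Big)^{-2}=\int_0^\infty r\,e^{-r}e^{ir(Y-t)/B}\,dr,\qquad f_t(Y)=\int_Y^\infty|s_t(Y')|^2\,dY' .
\]
Then $|s_t'|\le2|s_t|/B$. The integral representation shows that $s_t$ only raises the frequency. So $s_t\Phi_l$ is again supported in $\omega>0$. We introduce the finite quantities
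\[
\mathsf X^2=\sum_{l=1}^n\int_{-\infty}^0\|s_t\Phi_l\|^2\,dt,\qquad\mathsf P^2=\sum_{l=1}^n\int_{-\infty}^0\|s_t\,\pp\,\Phi_l\|^2\,dt .
\]

\subsection{Step 1: The atom is slower than light}
Write $\Phi=\Phi_l$ and $s=s_t$. Since $s\Phi$ has positive frequencies,
\[
\Re\langle s\Phi,s\,\omega\Phi\rangle=\langle s\Phi,\omega\,s\Phi\rangle+\Re\langle s\Phi,is'\Phi\rangle\ge-\frac2B\|s\Phi\|^2 .
\]
An integration by parts gives
\[
\Re\langle s\Phi,s\,\pp^2\Phi\rangle\ge\|s\,\pp\Phi\|^2-\frac4B\|s\Phi\|\,\|s\,\pp\Phi\| .
\]
By \eqref{lower}, $H-\pp^2/2m\ge-C\lambda^2$. We now take the real part of the scalar product of \eqref{rec} with $|s_t|^2\Phi_l$, sum over $l$, and integrate over $t<0$. Since $\Re\zeta\le E_1$ and $\int|s_t|^2\,dt\le CB$, we obtain
\[
\frac{\mathsf P^2}{2m}\le\Big(E_1+C\lambda^2+\nu+\frac2B\Big)\mathsf X^2+\frac{2}{mB}\,\mathsf X\,\mathsf P+C|\lambda|\sqrt{Bn}\;\mathsf X .
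\]
Because $E_1<m/2$, we can choose $v$ with $\sqrt{2E_1/m}<v<1$. We fix $B$ large, in terms of $m$, $E_1$ and $v$. For small $\lambda$ and $\nu$, the last inequality implies
\begin{equation}\label{slow}
\mathsf P\le vm\,\mathsf X+C|\lambda|\sqrt n .
\end{equation}

\subsection{Step 2: The commutator}
Since $f_t'=-|s_t|^2$ and $\nabla_xY=-\hat k$,
\begin{equation}\label{comm}
2\Im\langle f_t\Phi_l,\bH\Phi_l\rangle=\langle\Phi_l,i[\bH,f_t]\Phi_l\rangle=-\|s_t\Phi_l\|^2+\frac1m\Re\langle s_t\Phi_l,s_t\,\hat k\cdot\pp\,\Phi_l\rangle .
\end{equation}
We have $f_t\ge0$ and $\Im\zeta\ge\nu$. By \eqref{rec} and the Cauchy--Schwarz inequality, the left side of \eqref{comm} is at least
\[
\nu\langle\Phi_l,f_t\Phi_l\rangle-\nu\langle\Phi_{l-1},f_t\Phi_{l-1}\rangle-2|\lambda|\,|\langle f_t\Phi_l,G\psi_l\rangle| .
\]
In the sum over $l$, the first two terms telescope to a non-negative number.

To integrate over $t<0$, put
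\[
\bar s(Y)^2=\int_{-\infty}^0|s_t(Y)|^2\,dt,\qquad\bar f(Y)=\int_{-\infty}^0f_t(Y)\,dt=\int_Y^\infty\bar s(Y')^2\,dY' .
\]
The function $\bar s^2$ is bounded above and below by positive multiples of $(1+Y_+)^{-3}$. Hence $\bar f/\bar s\le C(1+|Y|)$. By \eqref{G},
\[
\int_{-\infty}^0|\langle f_t\Phi_l,G\psi_l\rangle|\,dt\le\|\bar s\,\Phi_l\|\,\|(\bar f/\bar s)\,G\psi_l\|\le C\|\bar s\,\Phi_l\| .
\]
Since $\mathsf X^2=\sum_l\|\bar s\,\Phi_l\|^2$, we arrive at
\[
\mathsf X^2\le m^{-1}\mathsf X\,\mathsf P+C|\lambda|\sqrt n\;\mathsf X .
\]

\subsection{Step 3: Conclusion}
Inserting \eqref{slow} gives $(1-v)\mathsf X\le C|\lambda|\sqrt n$. Since $\bar s\ge c$ on $Y<0$, the first sum in Lemma \ref{mourre} is at most $C\lambda^2n$.

For the second sum, \eqref{rec} is replaced by $(\bH-\bar\zeta)\Phi_l=i\nu\Phi_{l-1}-\lambda GT^{*l}\psi$. We keep the same functions $s_t$, integrate over $t>0$, and take $f_t(Y)=\int_{-\infty}^Y|s_t(Y')|^2\,dY'$. Step 1 is unchanged. In Step 2, the right side of \eqref{comm} and the terms containing $\nu$ and $\Im\zeta$ all change sign. The same inequality for $\mathsf X$ results, and now $\bar s\ge c$ on $Y>0$. \qed

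\end{document}
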